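# Almost every tuple in PSL(2,ℝ) is geometric or redundant

Claude

*Autonomous unpublished manuscript*

**Abstract.** For n ≥ 3 we determine all primitive stable representations Fₙ → PSL(2,ℝ). They are the Schottky representations and the holonomies of hyperbolic surfaces with a single cusp or a single cone point of angle less than 2π. Almost every other representation is redundant, so Aut(Fₙ) acts ergodically on the complement. This settles the real case of the decomposition problem of Minsky and Lubotzky. The same method shows that every generating tuple of every cocompact Fuchsian group, including a triangle group, comes from a special almost orbifold covering.

## 1. Introduction

Let G = PSL(2,ℝ), and let F = Fₙ be free of rank n. Nielsen classes of n-tuples in G are the orbits of Aut(F) on Hom(F,G) = Gⁿ, which carries Haar measure. A representation ρ: F → G is

- *redundant* if some proper free factor has dense image;
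- *primitive stable* if an orbit map from the Cayley tree to ℍ² sends the axes of all primitive elements to uniform quasigeodesics;
- *Schottky* if it is faithful and convex cocompact;
- a *cone holonomy of angle θ* if n = 2g and, under some isomorphism F ≅ π₁(S∖p), it is the holonomy of a closed oriented hyperbolic surface S of genus g with one cone point p of angle θ. Angle 0 means a cusp.

### Previous results

**Discrete groups.** Louder [Lo] proved that a closed surface group has one Nielsen class of generating tuples of each size. Dutra [D1] proved that generating tuples of sufficiently large 2-orbifold groups come from special almost orbifold coverings. Dutra and Weidmann [DW] proved corresponding uniqueness and irreducibility results. These proofs use splittings, so they exclude triangle groups. For triangle groups Dutra treated pairs and asked about arbitrary tuples [D2, Question 1.2].

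**Arbitrary tuples.** Minsky [Mi] proved that the primitive stable set 𝒫𝒮 is open, contains the Schottky representations, and is disjoint from the redundant set ℛ. He also proved that Out(F) acts properly discontinuously on 𝒫𝒮 modulo conjugation. Gelander and Minsky [GM] proved that ℛ is open and that Aut(F) acts ergodically on it.

The problem raised in [Mi, §5] and [Lu], for PSL(2,ℂ) and PSL(2,ℝ), is whether these two sets account for almost everything; see [Su] for a recent survey. The nonarchimedean analogue is known [Gl, GL]. Over ℝ, rank two is understood [Go, LX]. In higher rank, cone holonomies were known to be primitive stable for θ = 0 [Mi] and, by Nair [N], for θ < π.

### New results

**Theorem A.** *Let n ≥ 3 and ρ: Fₙ → G. The following are equivalent.*

1. *ρ is primitive stable.*
2. *Every primitive element has hyperbolic image, and for each L only finitely many primitive conjugacy classes have translation length at most L.*
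3. *ρ is Schottky, or is a cone holonomy of angle θ ∈ [0,2π).*

**Theorem B.** *Let n ≥ 3.*

*(a) Suppose ρ: Fₙ → G is faithful, non-discrete and not redundant. Then n = 2g. Moreover, either ρ is a cone holonomy of angle in (0,2π), or ρ([a₁,b₁]⋯[a_g,b_g]) is parabolic for some basis.*

*(b) The set 𝒫𝒮 ⊔ ℛ has full measure in Gⁿ, and Aut(Fₙ) acts ergodically on the complement of 𝒫𝒮.*

*(c) If n is odd, every faithful representation with dense image is redundant, and Aut(Fₙ) acts ergodically on the set of representations with dense image.*

Let O be a closed oriented 2-orbifold. Consider a branched cover S → O which is an orbifold covering except at one point p, where the local degree is at most the order of the image point. Delete a small disc about p. The resulting map η: O′ → O is a *special almost orbifold covering* [D1].

**Theorem C.** *Let Γ < G be any cocompact Fuchsian group. Every finite generating tuple of Γ is the image of a generating tuple of π₁^orb(O′) under a special almost orbifold covering O′ → ℍ²/Γ.*

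This answers Dutra's question for hyperbolic triangle groups. We make no claim about PSL(2,ℂ).

Sections 2–5 show that a shortest carrier graph is the spine of a hyperbolic cone surface. Minimal carrier graphs go back to White [W]. Leftmost paths in ℍ² also appear in Markowitz's discreteness algorithm [Ma]. Section 6 is independent of Sections 2–5 and proves primitive stability for all angles below 2π.

## 2. Periodic polygons

A *periodic polygon* is a path β: ℝ → ℍ² with the following properties:

- it is a nondegenerate geodesic segment on each [j,j+1];
- it turns left through an angle in (0,π) at each integer;
- β(t+N) = γβ(t) for some integer N ≥ 1 and some γ ∈ G.

Call it *simple* if it is injective on every interval [t,t+N]. For fixed N this is an open condition.

**Lemma 2.1.** *Let β be simple, and let o ∈ ℍ² ∪ ∂ℍ² be fixed by γ. Then o lies strictly to the left of the geodesic through each side of β. If γ is elliptic, one period subtends an angle less than 2π at o.*

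*Proof.* By simplicity, γ ≠ 1 and β avoids o. Define a γ-invariant function h as follows:

- if γ is elliptic, h is the distance to o;
- if γ is parabolic, h is a Busemann function decreasing towards o;
- if γ is hyperbolic, h is the signed distance to the axis, with the sign chosen so that max h∘β > 0.

Let h∘β have a minimum at t₁ and a maximum at t₀ ∈ (t₁,t₁+N). The set C = {h ≤ h(β(t₀))} is strictly convex, so a = β(t₀) is a corner.

Use coordinates (x,h), where x is constant on geodesics orthogonal to the level curves and γ translates x. In the elliptic case, pass to the universal cover of ℍ²∖o. Orient x so that, moving in the positive direction, smaller values of h lie on the left. Over one period, x∘β increases by a constant D.

We claim that D > 0. Extend the embedded arc β[t₁,t₁+N] by the two vertical rays going down from its endpoints. This gives a properly embedded line in the coordinate plane. The vertical ray going up from a meets this line only at a. It leaves on the right side of the line, because β turns left at a and stays in C. So the half-strip between the two downward rays lies on the left. This means that D > 0.

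Now use the Klein model, centred at o in the elliptic case. Put A = β[t₀,t₀+N] and a′ = γa. Since D > 0, the arc A subtends a positive Euclidean angle at o. In the non-elliptic case this is seen by homotoping A to the level arc from a to a′.

Let C′ be the intersection of a large square with the two half-planes supporting C at a and a′. Then o is interior to C′, and A meets ∂C′ only at its ends. Follow A by the counterclockwise arc of ∂C′ from a′ to a. The result is a simple closed polygon that always turns left, so it is convex. Both parts subtend positive angles at o. Hence o is inside the polygon, and the two angles sum to 2π. ∎

## 3. Shortest carriers

Let Λ be a free product of finitely many cyclic groups, not virtually cyclic. Call σ: Λ → G *reduced* if:

- **(R1)** σ is injective on finite subgroups;
- **(R2)** no infinite free factor of Λ fixes a point of ℍ²;
- **(R3)** if Λ = Λ′ ∗ C with C finite and nontrivial, then every element of σ(Λ′) fixing the fixed point of σ(C) belongs to σ(C).

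A *carrier* is a cocompact simplicial Λ-tree T, with trivial edge stabilizers and finite vertex stabilizers, together with an equivariant map f: T → ℍ² that is geodesic on edges. Its length is the sum of the image lengths over edge orbits.

**Proposition 3.1.** *Suppose σ is reduced and has a carrier of minimal length. Then one of the following holds.*

*(a) σ is discrete and faithful.*

*(b) σ is the holonomy of S∖p, with Λ = π₁^orb(S∖p). Here S is a closed oriented hyperbolic cone surface with orbifold points of angles 2π/qᵢ and one further point p of angle θ ∈ (0,2π].*

*Proof.* We repeatedly use the following *exchange*. Suppose an edge orbit occurs exactly once, ignoring orientation, in a segment [y,y′] of T. Delete this orbit and insert a free orbit of edges joining ky to ky′, for k ∈ Λ. The result is again a tree. Indeed, attach the new edges to T, and attach discs along the translates of the resulting circuit. This complex collapses onto both graphs.

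**Step 1: vertices.** Take a minimal carrier and collapse its edges of length zero. The new vertex stabilizers are free factors fixing points, so they are finite by (R2).

At a vertex with trivial stabilizer, first variation shows that the outgoing unit vectors sum to zero. Erase such vertices if they have valence two.

Two outgoing edges in different orbits of oriented edges make an angle of at least 2π/3. Otherwise we could equivariantly replace their initial segments by a shorter tripod. So a vertex with trivial stabilizer is trivalent, with angles 2π/3. A vertex with stabilizer of order q ≥ 2 has just one orbit of outgoing edges, with angles 2π/q. In particular, f is locally injective and gives T a ribbon structure.

**Step 2: faces.** A *face* is a line in T that always takes the leftmost turn. Its stabilizer is an infinite cyclic group ⟨γ⟩, with γ translating forwards. One period contains each orbit of oriented edges at most once. Since T is not a line, the image of a face is a periodic polygon. Vertices with q = 2 are not counted as corners.

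Suppose there is more than one orbit of faces. By connectedness, each face then has an edge orbit occurring exactly once per period. An exchange on [y,γy] shows that ⟨γ⟩ is a free factor. By (R2), σ(γ) is parabolic or hyperbolic.

**Step 3: coincidences.** *Let y ≠ y′ lie on a face, at most one period apart, with f(y) = f(y′). Then y′ = ky for some k ∈ ker σ.*

Say y comes first. Subdivide so that y and y′ are vertices and the first edge e = [y,y₁] ends in a new orbit of vertices. The reverse of some translate of e occurs in [y,y′]. Otherwise we could exchange e for an edge of length zero.

Suppose y has trivial stabilizer. Exchange e, using the segment [y₁,y′]. This detaches e from y and reattaches it at y′. The length is unchanged, so the new carrier is also minimal, and the unit vectors at y still sum to zero. The vertex y has lost the direction of e, so it must have gained the same direction. Thus y′ = ky, where σ(k) fixes a unit tangent vector. Hence σ(k) = 1.

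Suppose instead that y has a nontrivial stabilizer C. In a face, a reversed translate of e is followed by a translate of e. Hence y′ = γy, and the open segment (y,y′) lies in one component T′ of T∖Λy. Its first and last edges are in the same orbit, so y′ = k′y with k′ ∈ Stab(T′). The image of y is a leaf of T/Λ, so Λ = Stab(T′) ∗ C. By (R3), the coset k′C meets ker σ, as required.

**Step 4: pushing off.** Move each corner of the image of a face a distance ε to the left along its bisector. Call the new periodic polygon β_ε. We claim that, for small ε, it is simple if σ(γ) ≠ 1, and one period is a simple closed polygon if σ(γ) = 1.

Otherwise, forbidden self-intersections accumulate, as ε → 0, at a pair y, y′ = ky as in Step 3. Consider the face near y, and the k⁻¹-translate of the face near y′. If these are different face germs at y, their push-offs lie in disjoint open sectors at f(y) and do not meet. If they are the same germ, then k = γ and σ(γ) = 1. The only nearby coincidences are then exactly one period apart. Both cases give a contradiction.

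**Step 5: filling in.** Attach to T the thin strips between each face and its push-off. The quotient by Λ is a compact hyperbolic orbifold with boundary and with holonomy σ. Fill each boundary curve as follows.

- If σ(γ) = 1, attach the convex polygon bounded by β_ε and mark an interior point.
- If σ(γ) is elliptic, join the sides of one period to its fixed point. By Lemma 2.1, these triangles glue to a disc with a cone point of angle less than 2π. Attach this disc.
- Otherwise, Lemma 2.1 shows that β_ε crosses the geodesics through an ideal fixed point monotonically. So β_ε is a properly embedded line. Attach the region on its left, modulo σ(γ). This gives a cusp or a funnel.

If only the third case occurs, we obtain a complete hyperbolic orbifold, and (a) holds. Otherwise Step 2 shows that there is only one orbit of faces, and (b) holds. ∎

**Remark 3.2.** Let Λ = F, and suppose no face has trivial holonomy. Step 5 then uses only that the thickened tree immerses, that the polygons β_ε are simple, and that no primitive element is elliptic. The first two conditions persist under small perturbations of (σ,f).

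## 4. Proof of Theorem C

View the tuple as an epimorphism F → Γ. Consider its factorizations F ↠ Λ → Γ in which Λ is a free product of k infinite and r nontrivial finite cyclic groups, and the second map σ satisfies (R1). Minimize 2k+r. Subject to this, maximize the sum of the orders of the finite factors. This is possible because torsion in Γ has bounded order.

An infinite free factor fixing a point could be replaced by its finite cyclic image, lowering 2k+r. So (R2) holds.

Suppose (R3) fails for Λ = Λ′ ∗ C and an element y ∈ σ(Λ′). By Grushko's theorem and the Euclidean algorithm, F has a basis whose last element xₙ maps to a generator of C, while the others map to generators of Λ′. Let s ∈ Γ be the image of xₙ. The finite cyclic group ⟨s,y⟩ is generated by syˡ for some l, by the Chinese remainder theorem. Multiply xₙ by a word in the other basis elements representing yˡ. This gives a factorization through Λ′ ∗ ⟨s,y⟩, contradicting maximality. Hence σ is reduced.

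Next we find a minimal carrier. In a minimizing sequence, we may assume that vertices with trivial stabilizer have valence at least three. There are then finitely many quotient graphs of groups. Since σ(Λ) = Γ is cocompact, we can choose fundamental domains whose images lie in a fixed compact set. Since Γ is discrete, there is a subsequence along which the graph of groups and the images of its standard generators are constant, and the vertex positions converge. The limiting positions define a minimal carrier.

The group Γ is not virtually free, so case (b) of Proposition 3.1 holds. The developing map descends to a branched cover S → ℍ²/Γ, which is an orbifold covering away from p. If it has local degree d at p, over a point of order q, then 2πd/q = θ ≤ 2π. So d ≤ q. Deleting a disc about p gives a special almost orbifold covering that induces σ. The image in Λ of the original basis of F is the required tuple. ∎

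If Γ is torsion-free, then d = q = 1, and the π₁-surjective covering S → ℍ²/Γ has degree one. This recovers Louder's theorem for orientable hyperbolic surfaces.

## 5. Proofs of Theorems A and B

### Theorem A

The implication (1) ⇒ (2) is immediate. The implication (3) ⇒ (1) is proved in [Mi] for Schottky representations and for θ = 0. We prove it for 0 < θ < 2π in Section 6.

Assume (2). Then ρ is reduced. It fixes no point of ∂ℍ², since otherwise the primitive elements x₁[x₂,x₃]ᵏ would all have the same translation length. So length attains a minimum on each marked graph.

A carrier of bounded length gives a basis in which all xᵢ and xᵢxⱼ (i ≠ j) have bounded translation length. By (2), these lie in finitely many conjugacy classes. Only finitely many bases up to conjugacy have this property [Mi, proof of Lemma 3.4]. Hence a minimal carrier exists.

Apply Proposition 3.1. If there are several orbits of faces, they represent primitive elements, so all ends are funnels and ρ is Schottky. If there is one, ρ is Schottky or is a cone holonomy with θ ∈ [0,2π].

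If θ = 2π, then ρ kills [a₁,b₁]r, where r = [a₂,b₂]⋯[a_g,b_g] ≠ 1. The elements (b₁⁻¹r)ᵏa₁b₁ᵏ, for k ≥ 1, are primitive and pairwise non-conjugate. They all have image ρ(a₁), which contradicts (2). So (3) holds. ∎

### Theorem B(a)

Let ρ be faithful and not redundant. A non-discrete, non-solvable subgroup of G is dense. So every free factor of rank two has discrete image. In particular, no primitive element is elliptic.

Let L be the infimum of the lengths of carriers. It need not be attained, so we pass to a limit.

**The limit.** Allowing edges of length zero, take a minimizing sequence with a fixed trivalent quotient graph Y. Choose frames equivariantly at the images of the vertices. Each carrier then becomes a labelling A of the oriented edges s of Y by elements A_s ∈ G, with reversed edges receiving inverse labels. Its length ℓ(A) is the sum of d(i,A_s i) over unoriented edges, where i ∈ ℍ² is a base point.

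A subsequence of these labellings Aᵏ converges to a labelling A^∞. The holonomies ρ_k: π₁Y → G converge to a representation ρ_∞. Each ρ_k equals ρ up to conjugation and an isomorphism π₁Y ≅ F.

No primitive element x has ρ_∞(x) elliptic, because ellipticity is an open condition. Nor can ρ_∞(x) be trivial: for another element x′ of the same basis, the pair ρ_k(x), ρ_k(x′) would eventually violate Jørgensen's inequality. So ρ_∞ is reduced.

A carrier for ρ_∞ of length less than L would perturb to one for ρ_k. Hence A^∞ is minimal. By Step 1 it has no edge of length zero, since collapsing such an edge would create a vertex of valence at least four.

If no face has trivial ρ_∞-holonomy, Remark 3.2 applies to ρ_k for large k. Then ρ is discrete, or is a cone holonomy of angle in (0,2π).

**The closed case.** Otherwise Y has one face, n = 2g, and the face word c is a product of g commutators in a basis. By Step 4, the face develops under A^∞ onto the boundary of a compact convex polygon P. This polygon glues up to a closed hyperbolic surface.

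For a labelling A near A^∞, write the holonomy of c as exp ξ, where ξ is a small Killing field. A Killing field has constant tangential component along any geodesic. Identify the Lie algebra of G with Minkowski space, so that this component is the inner product with the normal of the geodesic. The fields with nonpositive component along every counterclockwise side of P then form the cone over P. Its nonzero elements are the clockwise rotations about points of P. Let 𝒞 be the larger, open cone of clockwise rotations about points at distance less than 1 from P.

*If A is close enough to A^∞ and ξ ∈ 𝒞, then A defines a cone holonomy of angle less than 2π.*

By compactness, it suffices to prove this when the centre o′ of ξ is near a given point o. Move the marked point of the closed surface to o, and take a geodesic triangulation with this single vertex. The developed triangles have vertices ρ_∞(w)o. Replace these by ρ_A(w)o′, where ρ_A is the holonomy of A. The perturbed triangles glue to a cone surface with holonomy ρ_A. Its angle is 2π minus the small rotation angle of exp ξ.

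*There are κ, K > 0 such that, if A is close enough to A^∞ and ξ ∉ 𝒞, then an automorphism of π₁Y preserving the conjugacy class of c moves A by at most K|ξ| and lowers ℓ by at least κ|ξ|.*

By compactness, ξ has component at least 2κ|ξ| along some side s of P. Starting from s, write the face word as s v s⁻¹ w. The loops v and w do not involve s. The substitution

s ↦ w⁻¹ s v⁻¹ = (s v s⁻¹ w)⁻¹ s

is a homotopy equivalence of Y, and it conjugates the face word by w. It changes only the label of s, and by O(|ξ|). If s develops to [y,y′], its new length is d(exp(ξ)y, y′). First variation gives the claim.

Now start at Aᵏ and repeat this move as long as ξ ∉ 𝒞. Every labelling obtained is a carrier for ρ, so it has length at least L. The total distance moved is therefore at most (K/κ)(ℓ(Aᵏ)−L). For large k, the process never leaves the neighbourhood in which the two claims hold.

If the process stops, ρ is a cone holonomy of angle less than 2π. Otherwise the sum of the successive |ξ| is finite, so ξ → 0. The conjugacy class of the holonomy of c is constant along the process, so its squared trace is 4. By faithfulness it is parabolic. ∎

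### Theorem B(b) and (c)

For w ≠ 1, the equation tr²ρ(w) = 4 defines a proper analytic subset of Gⁿ. So almost every ρ is faithful and has no parabolics. If such a ρ is discrete, it is Schottky. By part (a) and Theorem A, almost every ρ therefore lies in 𝒫𝒮 ∪ ℛ. Ergodicity follows from [GM].

For odd n, part (a) gives the first assertion of (c). By Theorem A, the dense representations then contain ℛ and are disjoint from 𝒫𝒮. This gives the second assertion. ∎

## 6. Cone holonomies are primitive stable

Let ρ be the holonomy of a surface S of genus g ≥ 2 with one cone point p of angle θ ∈ (0,2π).

### 6.1. Deformation to a cusp

Take a geodesic (Delaunay) triangulation of S with the single vertex p, and add the same number r to all side lengths. By L'Huilier's formula, the area of each triangle increases to π as r → ∞. So the cone angle decreases to 0. Along each edge, the offset between the two incircle tangency points is constant. The structures therefore converge to a complete cusped surface Σ.

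This gives a path of holonomies ρ_t, for t ∈ [0,1], with angles θ_t. Here ρ₁ = ρ, θ₀ = 0, and 0 < θ_t < 2π for t > 0.

Let F act on the upper half-plane through ρ₀, with the stabilizer of ∞ generated by c(z) = z+1. For t > 0, ρ_t(c) is the counterclockwise rotation through θ_t about a point o_t, and o_t → ∞ as t → 0. Put o = o₁.

Lift ρ_t to the universal cover of G, which acts on ℝ commuting with x ↦ x+1. The translation number of the lift of c is continuous in t and congruent to θ_t/2π modulo 1. By the Milnor–Wood inequality (see [EHN]), its absolute value is at most 2g−1. Equality holds for the cusped structure. So the translation number is 1−2g+θ_t/2π, and

**(1)** the lift of ρ_t(c⁻¹) moves every point of ℝ forward by more than 2g−2.

An *arc* is a simple geodesic in Σ from the cusp to itself. A *decomposition* Δ is a family of disjoint arcs cutting Σ into ideal polygons. Its dual ribbon graph Y_Δ has one face. The two sides at a corner of a polygon are different arcs, since otherwise a loop of Y_Δ would bound a face by itself.

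A nontrivial element of F *misses* a corner if its cyclically reduced loop in Y_Δ never takes the corresponding turn, in either direction. A set of elements is *uniform* for a representation if their axes map to uniform quasigeodesics.

### 6.2. Missing two corners

**Lemma 6.1.** *Fix t > 0, a decomposition Δ, and two of its corners. The elements missing both corners are uniform for ρ_t.*

*Proof.* Let w miss both corners, and put Y = Y_Δ. Lift Y to the universal cover of the closed surface S. It divides this plane into tiles indexed by π₁(S,p).

*The lift of w is embedded.* Otherwise it contains an embedded circuit, all but at most one of whose turns are taken by w. The circuit bounds a finite set 𝒟 of tiles. It suffices to show that the circuit takes a turn of every corner type.

Fix a corner, and let a, b ∈ π₁(S,p) be its two sides, viewed as simple loops. They are nontrivial and are not proper powers. Also b ≠ a^{±1}, since disjoint simple loops that are homotopic rel p cobound a disc. So a and b do not commute, and they freely generate a free subgroup of π₁S. In particular, no positive word in a and b is trivial.

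As 𝒟 is finite, some tile τ ∈ 𝒟 therefore has τa, τb ∉ 𝒟. Both edges of τ at the given corner lie on the circuit, so the circuit takes this turn.

It follows that w lifts to an embedded core curve in an annular cover of S. By Scott's separability theorem [Sc], it lifts to an essential embedded loop in a finite cover S′. After a further double cover if necessary, this loop is nonseparating. Let S′ have degree d and genus g′, so that 2g′−2 = d(2g−2).

*Hyperbolicity is robust.* Label the oriented edges of Y by elements of the universal cover of G so as to realize the lift of ρ_t. Pull these labels back to S′. Let A₁,…,A_m be the labels along the embedded loop.

Let R_ε be the rotation through ε about the base point i, and replace every A_j by R_εA_j. Every face of S′ has the same number of edges as the face of Y. So there is ε₀ > 0, independent of w and S′, such that inequality (1) still holds for every face when |ε| ≤ 2ε₀.

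Choose standard generators a_j, b_j of S′ minus the face centres, with a₁ freely homotopic to our loop. Their commutator product is a product of d conjugates of face loops. Its holonomy therefore moves every point forward by more than 2g′−2.

Any commutator moves each point by less than 2. Suppose a₁ had elliptic or trivial holonomy. We may then conjugate it to a translation of ℝ. The element b₁a₁b₁⁻¹ has the same translation number, so it agrees with a₁ at some point. Thus [a₁,b₁] has a fixed point, and the whole product moves some point by less than 2(g′−1). This is a contradiction.

Parabolic holonomy is also impossible, since a slight change of one label would make it elliptic. So R_εA₁⋯R_εA_m is hyperbolic for all |ε| ≤ 2ε₀.

*Uniformity.* We use the standard monotonicity argument for SL(2,ℝ)-cocycles; compare [ABY]. Let u_j(ε) and s_j(ε) be the attracting and repelling points of the cyclic product starting at j, in the angular coordinate about i. Both satisfy x_j = ε + A_j(x_{j+1}). Differentiating and solving these periodic equations gives u_j′ ≥ 1 and s_j′ < 0. The two points never meet, so u_j travels less than a full turn.

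Hence J_j = u_j([−ε₀,ε₀]) is an interval of length between 2ε₀ and 2π−2ε₀. The interval A_jJ_{j+1} is J_j shortened by ε₀ at each end.

The geodesics spanning the intervals A₁⋯A_{j−1}J_j are therefore nested, and consecutive ones are at least ε₀ apart. Each lies within a bounded distance of A₁⋯A_{j−1}i. So these points form a uniform quasigeodesic. ∎

Completing a given arc to a triangulation gives the following consequence.

**(2)** Nontrivial elements carried by the complement of an arc are hyperbolic under every ρ_t. For a fixed arc, their ρ-translation lengths have a positive lower bound.

**Lemma 6.2.** *Let a, b ∈ F. Suppose the geodesics (∞,a∞) and (∞,b∞) project to two disjoint arcs, and the four points a^{±1}∞, b^{±1}∞ lie in an interval of length less than 1. Then ρ_t(a) and ρ_t(b) have no common fixed point on ∂ℍ², for any t.*

*Proof.* The two truncated arcs, together with a high horocyclic segment over the interval, form an embedded graph in Σ. Its group ⟨a,b⟩ is free of rank two, and its neighbourhood is a pair of pants or a one-holed torus.

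The claim is clear for t = 0, so let t > 0. If a boundary curve of the neighbourhood is peripheral, the group contains a conjugate of the elliptic element ρ_t(c). Otherwise the neighbourhood is disjoint from an arc, and ρ_t is injective on ⟨a,b⟩ by (2). In neither case can the image lie in the solvable stabilizer of an ideal point. ∎

### 6.3. A McShane inequality

Let 𝒮 be the set of u ∈ ℝ for which (∞,u) projects to an arc. For u ∈ 𝒮, define λ_u, μ_u ∈ F by

λ_u∞ = u, λ_u⁻¹∞ ∈ (u−1,u), μ_u = λ_u c⁻¹.

These represent the two boundary curves of a neighbourhood of the arc and the cusp. By (2), they are hyperbolic for all t. Write w⁺ and w⁻ for the attracting and repelling fixed points of w.

The interval (λ_u⁺, μ_u⁺) contains u and is called its *gap*. McShane [Mc] proved that **the gaps are pairwise disjoint and their union has full measure in ℝ**. Tan, Wong and Zhang [TWZ] extended his identity to cone angles at most π. We need an inequality valid up to 2π.

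A corner of a triangulation lifts to the corner at ∞ of a triangle (∞,u,v) with u < v. Denote this corner by (u,v). Let (u,m,v) be the triangle across the opposite side. Flipping that side gives a triangulation with corners (u,m) and (m,v), the *children* of (u,v).

Fix a triangulation Δ₀. Starting from its corners, we obtain corners of each *depth*, finitely many modulo c.

By Mosher's combing lemma [Mo], every y ∈ 𝒮 is an endpoint of a corner of some depth. Here is a short proof. Give the arcs of Δ₀ weight 1, and repeatedly pass to the child containing y. At each flip, add the weight of the removed arc to both sides of the corner, and give the new arc weight 0. The arc of y is simple, so it never cuts off this corner. Its weighted crossing number therefore drops by at least the removed weight. The arcs of positive weight always cut Σ into polygons, so only finitely many consecutive flips remove weight 0. Hence the process ends.

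Suppose z ∈ ℝ is the attracting point of an element that is hyperbolic for all t. Let z_t be the corresponding attracting point for ρ_t. For two such points, let Θ_t(z,z′) be the continuous determination of the angle at o_t from z_t to z′_t that tends to 0 as t → 0. Put Θ = Θ₁, and write z ≺ z′ if Θ(z,z′) > 0.

The function Θ is additive, and Θ(z,cz) = θ. If z < z′, then Θ_t(z,z′) > 0 for small t. Hence:

**(3)** If z < z′ and z_t ≠ z′_t for all t, then z ≺ z′.

**Lemma 6.3.** *For u < v in 𝒮, we have λ_u⁺ ≺ μ_u⁺ ≺ λ_v⁺.*

*Proof.* A common ideal fixed point of ρ_t(λ_u) and ρ_t(μ_u) would be fixed by ρ_t(c). So (3) gives the first inequality.

For the second, the combing lemma reduces us to the case where (u,v) is a corner. Put ū = μ_u⁻¹∞ and v̄ = λ_v⁻¹∞. Then

v−1 < v̄ < u < v < ū < u+1, and ū−v̄ ≠ 1.

If ū−v̄ < 1, apply Lemma 6.2 to μ_u and λ_v. Disjointness of the gaps and (3) give the result.

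Otherwise v̄ < ū−1 < u < v. Lemma 6.2 then applies to the pair λ_u, λ_v and to the pair μ_u, μ_v. Put

γ = λ_vλ_u⁻¹ = μ_vμ_u⁻¹.

The ends of the two arcs are unlinked, so ⟨λ_u,λ_v⟩ = ⟨γ,λ_v⟩ is the group of a pair of pants with boundary curve λ_v. This pair of pants can be isotoped off the arc of v. So γ is hyperbolic for all t.

The limit set of this group lies on one side of the axis of λ_v. By disjointness of the gaps, its point λ_u⁺ lies in [λ_v⁻,λ_v⁺], so the whole limit set does. Hence γ⁺ < λ_v⁺. Symmetrically, μ_u⁺ < γ⁺. Now Lemma 6.2 and (3) give μ_u⁺ ≺ γ⁺ ≺ λ_v⁺. ∎

Summing over one period, we obtain

**(4)** ∑_{u ∈ 𝒮/ℤ} Θ(λ_u⁺, μ_u⁺) ≤ θ.

Define the *ρ-length* of the arc of u to be d(o, ρ(λ_u)o). It is positive by (2).

**Corollary 6.4.** *Only finitely many arcs have ρ-length below a given bound.*

*Proof.* Otherwise, along a sequence of distinct arcs, ρ(λ_u) converges to some A ∈ G. By (4), the attracting points of ρ(λ_u) and ρ(μ_u) have a common subsequential limit. This ideal point is fixed by A and by Aρ(c)⁻¹. It is therefore fixed by the elliptic element ρ(c), which is impossible. ∎

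### 6.4. Deep corners are narrow

Let T₀ be the universal cover of the graph dual to Δ₀.

**Lemma 6.5.** *For u ∈ 𝒮, consider the shortest segment in T₀ from the axis of c to the axis of the stabilizer of u. These segments map to uniform quasigeodesics under ρ.*

*Proof.* We use Thurston's method of pleated surfaces. All constants below, except η, are independent of u.

Extend the arc of u to a triangulation, and send each ideal vertex k∞ to ρ(k)o. Build a cone surface S_u from hyperbolic triangles whose side lengths are the ρ-lengths plus a small η > 0.

For small η, each triangle admits a 2-Lipschitz map, affine on the sides, onto the triangle spanned by the images of its vertices. If the target triangle is degenerate, interpolate along perpendiculars to the long side. These maps give a ρ-equivariant 2-Lipschitz map h from the universal cover of S_u∖p to ℍ². We may assume that h has speed at least 1/2 on edges.

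The area and the cone angle of S_u are at most (4g−2)π. Since ρ(c) rotates through θ, the cone angle is at least ½ min(θ,2π−θ) for small η. By Corollary 6.4, essential simple loops at p have length bounded below. By the area bound, there is such a loop e₀ of length at most a constant L₀.

Consider an essential, non-peripheral simple closed curve of length at most 1. Either it is disjoint from e₀, or it comes within L₀ of p. In the second case it can be isotoped off an essential simple loop at p of length at most 2L₀+2. In both cases, by Corollary 6.4, it misses one of finitely many arcs. By (2), its length is bounded below.

Remove a disc of small fixed radius about p. The remaining surfaces S_u° have curvature −1 and bounded area. Their boundaries are round circles with collars of definite width. Their essential loops have length bounded below, because peripheral loops are at least as long as the boundary.

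By the usual compactness theorem for surfaces of bounded geometry, the S_u° are uniformly bi-Lipschitz to a fixed truncation Σ° of Σ. The bi-Lipschitz maps send the arcs of Δ₀ to arcs of bounded length. By Corollary 6.4, they lie in finitely many mapping classes. We may therefore choose them to preserve the markings.

Thus the universal cover of S_u° is uniformly and equivariantly quasi-isometric to T₀. Under this identification, h is at bounded distance from a fixed orbit map. This is because h sends the boundary line stabilized by c close to o.

The arc of u is an edge of S_u, and h maps its lift to a geodesic at speed at least 1/2. Push this lift out of the removed discs. Each passage through a disc subtends an angle less than π, so lengths grow by a bounded factor. Distance along the resulting path is therefore at most an affine function of the distance between h-images.

The corresponding path in T₀ joins the two axes. So it passes within bounded distance of every point of the segment between them, and the lemma follows. ∎

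**Corollary 6.6.** *There is M such that every corner (u,v) of depth M satisfies*

**(5)** Θ(μ_u⁺, λ_v⁺) < 2π−θ.

*Proof.* Associate to (u,v) the interval [μ_u⁺,λ_v⁺]. Passing to the children deletes one gap from it. By the combing lemma and McShane's theorem, the lengths of these intervals tend to 0 uniformly with the depth. In particular, their endpoints are limits of points of 𝒮.

By Lemma 6.5, the rays in T₀ from the axis of c to these endpoints map to K-quasigeodesics under ρ, for a fixed K. The rays with this property form a compact set modulo c.

On this set, the endpoint maps for ρ₀ and for ρ are continuous. The endpoint map for ρ₀ is injective, because no such ray is eventually peripheral. So z ↦ z₁ is uniformly continuous on the endpoints of our intervals.

By Lemma 6.3, 0 < Θ(μ_u⁺,λ_v⁺) < θ < 2π. This angle therefore tends to 0 uniformly with the depth. ∎

### 6.5. Missing one narrow corner

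**Lemma 6.7.** *If a corner (u,v) of a triangulation Δ satisfies (5), the elements missing it are uniform for ρ.*

*Proof.* We construct ping-pong intervals. Put α = λ_v and β = μ_u, and let T be the tree dual to the lift of Δ. Let e₀, e₁, e₂ be the oriented edges of T leaving the triangle τ = (∞,u,v) through the sides (u,v), (v,∞), (∞,u) respectively. Write e⁻¹ for the reverse of e.

Define the *successor* of an oriented edge by turning left, unless this cuts off a translate of our corner, in which case turn right. Successive edges circle one ideal vertex until they reach some translate ke₀. From e₀ they reach αe₀. So the successor ray of any edge e ends at a point φ(e) = kα⁺.

*The points φ(e)_t and φ(e⁻¹)_t are distinct for every t.* After translating, e crosses a side (∞,y) from left to right, with y ∈ [v−1,u]. Then φ(e) = α⁺ and φ(e⁻¹) = kα⁺, where k∞ = y and k⁻¹∞ ∈ [v−1,u]. If y and v give different arcs, apply Lemma 6.2 to k and α. Otherwise k = (c⁻¹α)^{±1}, and equality would force ρ_t(c) to fix α⁺_t.

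From now on, take all these points at t = 1. Let J(e) be the closed counterclockwise interval from φ(e⁻¹) to φ(e).

Consider a triangle that is not a translate of τ, with outgoing edges s₁, s₂, s₃ in counterclockwise order. Then φ(s_{j+1}⁻¹) = φ(s_j). The three points φ(s_j) are in counterclockwise order at t = 0, and they never collide. So the intervals J(s_j) have disjoint interiors.

At τ we have

- p₀ := α⁺ = φ(e₀) = φ(e₁⁻¹) = φ(e₂⁻¹),
- p₁ := cα⁺ = φ(e₁),
- p₂ := βp₁ = φ(e₂) = φ(e₀⁻¹).

Since β⁻¹ = λ_ū with u < ū < u+1, Lemma 6.3 gives

β⁺ ≺ β⁻ ≺ cβ⁺ ≺ p₁ and β⁺ ≺ p₀ ≺ p₁.

By (5), Θ(β⁺,p₁) = Θ(β⁺,α⁺) + θ < 2π. So p₁ lies in the counterclockwise interval from β⁻ to β⁺, where ρ(β) moves points counterclockwise. Hence p₀, p₁, p₂ are distinct and in counterclockwise order. The interior of J(e₀) = [p₂,p₀] is therefore disjoint from J(e₁) = [p₀,p₁] and from J(e₂) = [p₀,p₂].

Thus J(e′) ⊂ J(e) whenever e′ follows e without cutting off our corner. The terminal endpoints agree only if e′ is the successor of e. The initial endpoints agree only if e⁻¹ is the successor of e′⁻¹.

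We now make the inclusions strict. Choose counterclockwise tangent vectors ν(e) at φ(e), equivariantly, so that ν strictly decreases on passing to the successor. This is possible because the successor map has a single cycle modulo F, and ρ(α) contracts at its attracting point.

Move each φ(e) equivariantly by a small multiple of ν(e). Then J(e′) lies in the interior of J(e) for every allowed turn.

There are finitely many orbits of turns. So along any path missing the corner, the geodesics spanning the intervals are nested and a definite distance apart. Each is within bounded distance of the image of the corresponding edge. The path therefore maps to a uniform quasigeodesic. ∎

### 6.6. Conclusion

The *Whitehead graph* of a reduced loop at a vertex records which turns the loop takes there. Whitehead's lemma says that, for a primitive element in a rose, this graph is disconnected or has a cut vertex (see [Mi, §4]).

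The same then holds at some vertex of any Y_Δ. Indeed, collapsing an edge splices two Whitehead graphs, and a splice of 2-connected graphs is 2-connected.

Let w be primitive. The dual graph of Δ₀ is trivalent, so w misses a corner of Δ₀.

Suppose inductively that w misses a corner (u,v) of depth k in a triangulation Δ. Delete the opposite side. This gives a decomposition Δ′ containing a quadrilateral with sides

A = (∞,u), B = (∞,v), C = (u,m), D = (m,v).

The element w still misses the corner AB. If it misses another corner of Δ′, stop.

Otherwise the Whitehead graphs at all triangles of Δ′ are complete, and w takes the turns AC, CD and DB. It cannot take both AD and BC, since the graph at the quadrilateral would then contain the cycle ACBD. If w avoids AD, it misses the child (u,m). If it avoids BC, it misses the child (m,v).

So every primitive element either misses two corners in one of finitely many decompositions, or misses one of the finitely many corners of depth M. By Lemma 6.1, Corollary 6.6 and Lemma 6.7, the primitive elements lie in a finite union of uniform sets. Hence ρ is primitive stable. This completes the proofs of Theorems A and B. ∎

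## References

[ABY] A. Avila, J. Bochi, J.-C. Yoccoz, *Uniformly hyperbolic finite-valued SL(2,ℝ)-cocycles*, Comment. Math. Helv. 85 (2010).

[D1] E. Dutra, *Nielsen equivalence in closed 2-orbifold groups*, arXiv:2004.09326.

[D2] E. Dutra, *Nielsen equivalence in triangle groups*, arXiv:2101.05344.

[DW] E. Dutra, R. Weidmann, *Irreducible generating tuples of Fuchsian groups*, arXiv:2210.03611.

[EHN] D. Eisenbud, U. Hirsch, W. Neumann, *Transverse foliations of Seifert bundles and self homeomorphism of the circle*, Comment. Math. Helv. 56 (1981).

[Gl] Y. Glasner, *A zero-one law for random subgroups of some totally disconnected groups*, Transform. Groups 14 (2009).

[GL] Y. Glasner, A. Levinson-Sela, *Redundant generation in PSL₂(ℚ_p)*, arXiv:2609.37237.

[GM] T. Gelander, Y. Minsky, *The dynamics of Aut(Fₙ) on redundant representations*, Groups Geom. Dyn. 7 (2013).

[Go] W. Goldman, *The modular group action on real SL(2)-characters of a one-holed torus*, Geom. Topol. 7 (2003).

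[Lo] L. Louder, *Nielsen equivalence in closed surface groups*, arXiv preprint, 2010.

[Lu] A. Lubotzky, *Dynamics of Aut(Fₙ) actions on group presentations and representations*, arXiv:1109.0155.

[LX] J. Lee, B. Xu, *Bowditch's Q-conditions and Minsky's primitive stability*, Trans. Amer. Math. Soc. 373 (2020).

[Ma] A. Markowitz, *Recognition and constructive membership for discrete subgroups of SL₂(ℝ)*, arXiv:2410.18315.

[Mc] G. McShane, *Simple geodesics and a series constant over Teichmüller space*, Invent. Math. 132 (1998).

[Mi] Y. Minsky, *On dynamics of Out(Fₙ) on PSL₂(ℂ) characters*, Israel J. Math. 193 (2013); arXiv:0906.3491.

[Mo] L. Mosher, *Tiling the projective foliation space of a punctured surface*, Trans. Amer. Math. Soc. 306 (1988).

[N] A. K. Nair, *On dynamics of the mapping class group action on relative PSL(2,ℝ)-character varieties*, arXiv:2502.09513.

[Sc] P. Scott, *Subgroups of surface groups are almost geometric*, J. London Math. Soc. 17 (1978).

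[Su] *Dynamics and geometry of character varieties for surface groups*, survey, arXiv:2607.06473.

[TWZ] S. P. Tan, Y. L. Wong, Y. Zhang, *Generalizations of McShane's identity to hyperbolic cone-surfaces*, J. Differential Geom. 72 (2006).

[W] M. White, *Injectivity radius and fundamental groups of hyperbolic 3-manifolds*, Comm. Anal. Geom. 10 (2002).
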